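\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\bP}{\mathbf P}
\newcommand{\bx}{\mathbf x}
\newcommand{\ev}{\mathsf{ev}}
\newcommand{\wt}{\mathsf{wt}}
\newcommand{\PT}{\mathsf{PT}}
\newcommand{\Gr}{\mathsf{Gr}}
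\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\dlog}{dlog}

\title[Logarithmic pairs and the mirror of the Hilbert scheme]{Logarithmic stable pairs and the mirror of the Hilbert scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $U$ be an affine log Calabi--Yau surface with maximal boundary. We determine the logarithmic stable pair invariants of $U\times\PP^1$ in every degree $n$ over $\PP^1$, with prescribed asymptotics along finitely many fibers and point conditions along one more. They are the trace forms of a finitely generated commutative algebra. This is the mirror algebra of an affine deformation of the Hilbert scheme $U^{[n]}$, and it deforms the $n$th symmetric power of the mirror of $U$. We show that $U^{[n]}$ is a cluster variety up to codimension two, and compute the invariants from the theta functions of an explicit quiver.
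\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

A curve of degree $n$ in the product of a surface with $\PP^1$ is nearly the same thing as a rational curve in the Hilbert scheme of $n$ points. For $\CC^2$ and the resolutions of type $A$, this observation leads to an identification of relative Donaldson--Thomas theory with the quantum cohomology of the Hilbert scheme~\cite{MO,OP}. When Maulik and Ranganathan constructed logarithmic Donaldson--Thomas theory, they asked for a counterpart for open surfaces, with symplectic cohomology in place of quantum cohomology~\cite[Introduction]{MR20}.

For a log Calabi--Yau variety, the algebro-geometric form of degree zero symplectic cohomology is the \emph{mirror algebra}~\cite{GHK,GS,KY}. In this paper we answer that form of the question for every affine log Calabi--Yau surface with maximal boundary, and we compute both sides.

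\subsection{Main results}
We work over $\CC$. Start with a smooth projective toric surface with torus $T$ and coordinates $x,y$. Blow up $r$ distinct smooth points of its boundary, lying on the divisors with primitive ray generators $u_1,\dots,u_r\in\ZZ^2$. Let $Y$ be the result, $E_1,\dots,E_r$ the exceptional curves, and $D$ the strict transform of the boundary. We assume that $U=Y\smallsetminus D$ is affine. Every affine log Calabi--Yau surface with maximal boundary arises in this way~\cite[Proposition~1.3]{GHK}.

Fix $n\geq2$. Blowing up corners of $D$ does not change $U$, so we assume that the fan contains the rays $(1,0)$, $(0,\pm1)$ and $(-1,-n)$.

A \emph{contact datum} is a multiset $P\in\Sym^n\ZZ^2$. It prescribes the orders of $(x,y)$ on the $n$ branches of a multisection. Fix very general points $z_0,\dots,z_\ell\in\PP^1$ with $\ell\geq1$, and contact data $\bP=(P_1,\dots,P_\ell)$. Put $P_0=\{0,\dots,0\}$. Equip $Y\times\PP^1$ with the boundary $D\times\PP^1\cup Y\times\{z_0,\dots,z_\ell\}$. Let $(X|\partial X)$ be a smooth projective logarithmic modification which has a divisor over $z_i$ with ray $(p,1)$ for each $p\in P_i$.

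Consider curve classes that meet each such divisor with the multiplicity of $p$ in $P_i$, and have degree zero on the other boundary divisors. Such a class has degree $n$ over $\PP^1$ and is determined by its image $\beta\in H_2(Y,\ZZ)$. The space of logarithmic stable pairs has virtual dimension $2n$. It has an evaluation $\ev_0$ to the logarithmic Hilbert scheme of the divisor over $z_0$, which compactifies $U^{[n]}$. Define
\[
\langle P_1,\dots,P_\ell\rangle=\sum_{\beta,\chi}t^\beta q^{\chi-n}\int_{[\PT_{\beta,\chi}(X|\partial X)]^{\mathsf{vir}}}\ev_0^\star[\mathrm{pt}].
\]

These invariants are enumerative. Let $X^\circ\subset X$ be the union of the interior and the open strata of the divisors just named. Fix a very general $h\in U^{[n]}$. Let $\mathcal C(\bP)$ be the set of proper curves in $X^\circ$, in the classes above, that are flat over $\PP^1$ and have fiber $h$ over $z_0$.

\begin{mainthm}\label{A}
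The set $\mathcal C(\bP)$ is finite. Each $C\in\mathcal C(\bP)$ is smooth, possibly disconnected, and simply branched over $\PP^1$. If $b(C)$ is the number of branch points, then
\[
\langle P_1,\dots,P_\ell\rangle=\sum_{C\in\mathcal C(\bP)}t^{\beta(C)}\,(q+2+q^{-1})^{b(C)/2}.
\]
\end{mainthm}

The main result is that the invariants form an algebra. Put $\Lambda=H_2(Y,\ZZ)\oplus\ZZ$, and write $t^\beta q^e$ for the monomials of $\ZZ[\Lambda]$. Let $A_n$ be the free $\ZZ[\Lambda]$-module with basis $\theta_P$, for $P\in\Sym^n\ZZ^2$. Let $A_1$ be the Gross--Hacking--Keel mirror algebra of $U$, over $\ZZ[H_2(Y,\ZZ)]$.

\begin{mainthm}\label{B}
There is a unique commutative associative product on $A_n$, with unit $\theta_0$, such that the coefficient of $\theta_0$ in $\theta_{P_1}\cdots\theta_{P_\ell}$ is $\langle P_1,\dots,P_\ell\rangle$ for all $\ell\geq2$. It has the following properties.
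\begin{enumerate}[(i)]
\item The Hilbert scheme $U^{[n]}$ has a logarithmically smooth deformation to an affine log Calabi--Yau variety containing an open torus. The algebra $A_n$ is the Keel--Yu mirror algebra of this variety, after extending scalars and rescaling the basis by monomials.
\item The algebra $A_n$ is finitely generated. Its structure constants have nonnegative coefficients and are invariant under $q\mapsto q^{-1}$. The complex fibers of $\Spec A_n\to\Spec\ZZ[\Lambda]$ are Gorenstein, semi-log-canonical and $K$-trivial of dimension $2n$.
\item There is an isomorphism $A_n/(q+1)\cong(A_1^{\otimes n})^{S_n}$. It sends $\theta_P$ to the sum of $\theta_{p_1}\otimes\cdots\otimes\theta_{p_n}$ over the distinct orderings of $P$.
\end{enumerate}
\end{mainthm}

Thus the variable $q$ of stable pair theory deforms the symmetric power of the mirror surface.

Finally, we solve the theory. Section~\ref{sec:torus} gives explicit formulas for a unimodular skew form $\sigma$ on $N=\ZZ^{2n}$, vectors $v_j\in N$ indexed by a set $J$ of size $2n-1+r$, and a bijection $\nu\colon\Sym^n\ZZ^2\to N$. The matrix $\sigma(v_i,v_j)$ defines a quiver. Its cluster theta functions $\vartheta_v\in\ZZ[N][[\zeta_j:j\in J]]$ are recalled in Section~\ref{sec:theta}.

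\begin{mainthm}\label{C}
Outside codimension two, $U^{[n]}$ is a cluster variety for the data $(N,\sigma,v_j)$. Moreover
\[
\langle P_1,\dots,P_\ell\rangle=\sum_{d\in\ZZ_{\geq0}^J}\wt(\bP,d)\cdot\big[\zeta^d\mathsf z^0\big]\ \vartheta_{\nu(P_1)}\cdots\vartheta_{\nu(P_\ell)},
\]
where the bracket extracts a coefficient and $\wt(\bP,d)=t^\beta q^e$ is the monomial given by~\eqref{eq:wt}.
\end{mainthm}

\subsection{Expansions and the symplectic form}
A logarithmic stable pair can live on a complicated expansion of $X$. The tropical symplectic form obeys a conservation law along the associated $1$-complexes. When $\ev_0$ is general, this law forces the $1$-complex to be a union of rays through the origin. The support of the pair is then a smooth curve with tubes attached, and only the points of the cokernel can move. This gives Theorem~\ref{A}.

\subsection{Deforming the Hilbert scheme}
Hankel determinants provide an open torus in $U^{[n]}$, and hence a cluster structure. Its coefficients are special, as the compact curves in $U^{[n]}$ show, so the enumerative theorems for cluster varieties do not apply directly. We deform the Hilbert scheme until it is affine and prove that the torus survives. A multisection with $b$ branch points then deforms to $2^b$ rational curves. At each branch point there is a choice between two small resolutions, and the two choices differ by a factor of $q$. This reproduces the factor $(1+q)^b$ that comes from the cokernel of the stable pair.

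\subsection{Earlier work}
Keel--Yu~\cite{KY} proved that counts of rational curves define an algebra on any affine log Calabi--Yau variety containing a torus. Mandel~\cite{Man} identified these counts with theta functions for cluster varieties. We use both theorems. Johnston~\cite{Joh} compares the Keel--Yu algebra with that of Gross--Siebert.

For projective surfaces, Nesterov~\cite{Nes} relates sheaf counting to the Gromov--Witten theory of the Hilbert scheme by wall-crossing. Bousseau~\cite{Bou} used higher genus curves to construct a noncommutative deformation of $A_1$; the deformation here is commutative. For toric threefold pairs, Maulik--Ranganathan~\cite{MR26} prove the Gromov--Witten/pairs correspondence, and Parker~\cite{Par16} gives a tropical formula on the Gromov--Witten side.

Several of our tools have precedents. The conservation law is a tropical version of the Lagrangian property of evaluation maps, see~\cite{Par25}. Hankel coordinates on spaces of rational functions are from~\cite{FKRD,GSV}. The description of cluster varieties by blowups is from~\cite{GHKb}. The deformation is of the type introduced by Hitchin~\cite{Hit}, and is related to Hilbert schemes of noncommutative surfaces~\cite{NS,Rai}. For $U=T$, a quiver with $2n-1$ vertices is expected from gauge theory with adjoint matter~\cite{ACCERV}.

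\subsection{Scope}
The results concern the threefolds and insertions described above, and do not settle the conjectures of~\cite{MR20} for arbitrary pairs. We make no Floer-theoretic comparison between the mirror algebra and symplectic cohomology. We expect the general fiber of $\Spec A_n$ to be smooth and deformation equivalent to $U^{[n]}$, but do not prove this.

\subsection*{Outline of paper}
Section~\ref{sec:torus} constructs the cluster structure, and Section~\ref{sec:curves} studies curves through a general point. Theorem~\ref{A} is proved in Section~\ref{sec:pairs}. Section~\ref{sec:deform} counts curves in the affine deformation. Theorems~\ref{B} and~\ref{C} follow in Section~\ref{sec:algebra}, and Section~\ref{sec:example} contains an example. The proof that the torus survives deformation is postponed to Section~\ref{sec:persist}.

\subsection*{Background and conventions}
For logarithmic stable pairs we use the proper moduli stacks, relative obstruction theories and evaluation maps of~\cite[Sections~4--5]{MR20} and~\cite{MR23}. A regular form on a smooth variety is \emph{logarithmic} if it has logarithmic poles on a normal crossings compactification. This can be checked on a generically finite cover, and logarithmic forms on a torus are invariant. Since $U$ is an affine surface, there is an effective ample divisor $W$ on $Y$ with support $D$. We take it very ample and without higher cohomology.

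\section{A torus in the Hilbert scheme}\label{sec:torus}

\subsection{Preliminaries}
Put $Z=Y^{[n]}$, $H=U^{[n]}$ and $\Delta=Z\smallsetminus H$. A divisor $G$ on $Y$ induces a divisor $G^{(n)}$ on $Z$, and $\Delta=D^{(n)}$. For a line bundle $L$ on $Y$, we have by~\cite{Sca}
\begin{equation}\label{eq:scala}
H^\star(Z,\cO(G^{(n)}))=\Sym^nH^\star(Y,\cO(G)),\qquad H^\star(Z,\det L^{[n]})=\textstyle\bigwedge^nH^\star(Y,L).
\end{equation}
The variety $Z$ has no odd cohomology. The group $H^2(Z,\ZZ)$ is generated by the $G^{(n)}$ and $\det\cO^{[n]}$, which identifies $H_2(Z,\ZZ)$ with $\Lambda$. Let $B\subset H$ be the divisor of nonreduced subschemes, and $\delta$ a general fiber of its map to $\Sym^nU$. The class of $\delta$ is $(0,1)$.

The form $\dlog x\wedge\dlog y$ induces a logarithmic symplectic form $\sigma$ on $H$. Put $\Omega=\sigma^n$. The inverse of $\sigma$ extends to a Poisson structure on $Z$, as one checks at the generic points of $\Delta$. Its degeneracy divisor is $\Delta$.

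\subsection{Hankel coordinates}
For $1\leq k\leq n$ and $\epsilon\in\{0,1\}$, let $a_{k,\epsilon}$ be the determinant obtained by evaluating the $n$ monomials
\[
1,\ x,\ \dots,\ x^{n-k-1},\ x^\epsilon y,\ \dots,\ x^{\epsilon+k-1}y
\]
at $n$ points $(x_i,y_i)$. Let $a_0$ be the Vandermonde determinant of the $x_i$. The ratios $\xi_{k,\epsilon}=a_{k,\epsilon}/a_0$ are $2n$ rational functions on $H$.

If such a determinant $a$ has exponents $m_1,\dots,m_n$, put $\trop a(P)=\min\sum\langle m_i,p_i\rangle$, the minimum being over orderings of $P$. Let $N$ be the lattice with basis $e_{k,\epsilon}$, and define
\[
\alpha(P)=\trop a_0(P),\qquad \nu(P)=\sum_{k,\epsilon}\big(\trop a_{k,\epsilon}(P)-\alpha(P)\big)e_{k,\epsilon}.
\]
For $u\in\ZZ^2$ we write $\alpha(u)$ and $\nu(u)$ for the values at $\{u,0,\dots,0\}$.

\begin{proposition}\label{prop:torus}
The functions $\xi_{k,\epsilon}$ identify an open subset $\TT\subset H$ with $\Gm^{2n}$. Its complement consists of the following prime divisors $F_j$, along which $\xi$ has order $v_j\in N$:
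\[
\begin{array}{lll}
F_0=\overline{\{a_0=0\}}, & v_0=-\sum_{k<n}(e_{k,0}+e_{k,1}),&\\[2pt]
F_j=E_j^{(n)}, & v_j=\nu(u_j), & 1\leq j\leq r,\\[2pt]
F_{k,\epsilon}=\overline{\{a_{k,\epsilon}=0\}},\quad & v_{k,\epsilon}=e_{k,\epsilon}, & 1\leq k<n.
\end{array}
\]
The zero loci are those of sections of $\det\cO^{[n]}$ on $T^{[n]}$. The restriction of $\sigma$ to $\TT$ is the invariant form of a unimodular skew form on $N$, with bracket
\[
\{\log\xi_{k,\epsilon},\log\xi_{l,\epsilon'}\}=(k+\epsilon-l-\epsilon')\min(k,l).
\]
\end{proposition}

\begin{proof}
On $T^{[n]}$ the section $a_0$ vanishes simply along the prime divisor where two distinct points have the same $x$-coordinate, and nowhere else. The complement parameterizes ideals $(R(x),\,y-Q(x))$. Here $R$ is monic of degree $n$ with $R(0)\neq0$, and $Q$ is coprime to $R$ of degree less than $n$.

Expand $Q/R=\sum_{i\geq0}\mathsf m_ix^{-i-1}$. The Cauchy--Binet and Laplace formulas give
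\begin{equation}\label{eq:hankel}
\xi_{k,\epsilon}=\pm\det(\mathsf m_{\epsilon+i+j})_{0\leq i,j<k}=\pm\sum_{|I|=k}\frac{\prod_{i\in I}x_i^\epsilon y_i}{\prod_{i\in I,\,j\notin I}(x_i-x_j)}.
\end{equation}
In particular $\xi_{n,\epsilon}=\pm\prod x_i^\epsilon y_i$. The coefficients of $R$ give a linear recursion for the $\mathsf m_i$, which can be solved uniquely for $R$ when $\xi_{n,0}\neq0$. So $(\mathsf m_0,\dots,\mathsf m_{2n-1})$ identifies $T^{[n]}\smallsetminus F_0$ with $\{\xi_{n,0}\xi_{n,1}\neq0\}\subset\mathbb A^{2n}$.

With $\xi_{0,\epsilon}=1$, the function $\xi_{k,\epsilon}$ is $\pm\xi_{k-1,\epsilon}\mathsf m_{2k-2+\epsilon}$ plus a polynomial in the earlier $\mathsf m_i$. This triangular form gives the torus. By induction it also shows that $\xi_{k,\epsilon}$ is irreducible, since for $k\geq2$ it is not divisible by $\xi_{k-1,\epsilon}$: evaluate at the antidiagonal matrix.

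For $k<n$, formula~\eqref{eq:hankel} has a simple pole along $F_0$. For the order along $F_j$, expand each determinant along the point that approaches $E_j$. The complementary minors are linearly independent functions of the other points. The order is therefore $\min_i\langle m_i,u_j\rangle$.

The form $\sigma$ is logarithmic, so it is invariant on $\TT$, and its coefficients can be read from leading terms. In the region $|x_1|\gg\cdots\gg|x_n|$, with $|y_1|\gg\cdots\gg|y_n|$ on a much larger scale,
\[
\xi_{k,\epsilon}\sim\pm\prod_{i\leq k}x_i^{\epsilon+k-n}y_i.
\]
These monomials form a basis of the character lattice of $T^n$. This gives unimodularity and the bracket.
\end{proof}

\subsection{Valuations}

\begin{lemma}\label{lem:val}
The monomial valuation with weights $P$ on $\CC(T^n)$ restricts to the monomial valuation with weight $\nu(P)$ on $\CC(\TT)$. The map $\nu\colon\Sym^n\ZZ^2\to N$ is a bijection, and every $v_j$ is primitive.
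\end{lemma}

\begin{proof}
A divisorial valuation on the function field of a torus is monomial exactly when the invariant volume form has a pole along it. This condition is compatible with finite extensions, and $\Omega$ is an invariant volume form on both tori. Since $S_n$ permutes the extensions of a valuation transitively, restriction gives a bijection $\Sym^n\QQ^2\to N_\QQ$. Evaluating on the $\xi_{k,\epsilon}$ shows that it is $\nu$.

For a character $m$ of $T$, the $k$th elementary symmetric function of its $n$ values has valuation the sum of the $k$ smallest $\langle m,p_i\rangle$. So if $\nu(P)$ is integral, then so is $P$. The same functions show that the valuation $\nu(u_j)$ takes the value $-1$, so $\nu(u_j)$ is primitive.
\end{proof}

\subsection{The cluster structure}
Put $m_j=\sigma(v_j,\cdot)$. Given coefficients $c_j\in\CC^\star$, add to $\TT$ the toric divisors of the rays $\RR_{\geq0}v_j$. Blow up the locus $\xi^{m_j}=c_j$ in the $j$th divisor, and delete the strict transform of the toric boundary. The result is the \emph{cluster variety} $V(c)$, in the form given in~\cite{GHKb}.

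\begin{definition}
A \emph{model} is a smooth variety $V\supset\TT$ to which $\sigma$ extends as a symplectic form, such that $V\smallsetminus\TT$ is a union of prime divisors $F_j$, for $j\in J$, along which $\xi$ has order $v_j$.
\end{definition}

\begin{lemma}\label{lem:model}
On a model $V$, the function $\xi^{m_j}$ restricts to a constant $c_j$ on $F_j$. Outside codimension two, $V$ is isomorphic to $V(c)$.
\end{lemma}

\begin{proof}
Choose monomial coordinates $w_1,\dots,w_{2n}$, with $w_2=\xi^{m_j}$, such that $w_1$ has order one along $F_j$ and the others have order zero. The residue of $\sigma$ along $F_j$ is $\dlog w_2$. It vanishes, so $w_2$ is a constant $c_j$ on $F_j$.

The function $w'=(w_2-c_j)/w_1$ is regular at the generic point of $F_j$. There $\Omega$ is a unit times $dw_1\wedge dw'\wedge dw_3\wedge\cdots\wedge dw_{2n}$. Since $\Omega$ does not vanish, the birational map $V\dashrightarrow V(c)$ is \'etale at this point, and so is a local isomorphism.
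\end{proof}

Since $H$ is a model, this proves the first sentence of Theorem~\ref{C}.

\section{Curves through a general point}\label{sec:curves}

\subsection{Curves in a model}
Let $V$ be a model and let $h\in\TT$ be very general. A \emph{curve in $V$} is a morphism
\[
f\colon\PP^1\smallsetminus\{z_1,\dots,z_\ell\}\to V,\qquad f(z_0)=h.
\]
It has \emph{contact} $\bP$ if $\xi\circ f$ has order $\nu(P_i)$ at $z_i$. Its \emph{degree} is the vector $d_j=\deg f^\star F_j$.

\begin{lemma}\label{lem:free}
Every curve in $V$ is a general member of a family over a smooth base $M$, on which evaluation at any point of the domain is \'etale. The leading coefficient of $\xi\circ f$ at $z_i$ is also an \'etale map $M\to\TT$. In particular, curves are isolated and reduced. They avoid any prescribed subset of codimension two, and meet any prescribed divisor transversely.
\end{lemma}

\begin{proof}
Choose a normal crossings compactification of $V$. The maps with fixed domain form countably many varieties. Stratify them into smooth pieces on which the contact orders with the boundary are constant. Since $h$ is very general, $f$ lies on a piece $M$ on which evaluation at $z_0$ is submersive.

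Tangent vectors to $M$ give sections of $f^\star T^{\log}$. Choose $2n$ of them that form a basis at $z_0$. Their pairings under $\sigma$ are regular functions on $\PP^1$, hence constants. So they form a basis everywhere, and $f^\star T^{\log}$ is trivial. The scheme of maps is thus smooth of dimension $2n$ at $f$. The pullback of $\sigma$ under evaluation at $z$ is independent of $z$. Translating by $(z-z_i)^{-\nu(P_i)}$ and letting $z\to z_i$ gives the same conclusion for the leading coefficient. The last assertions follow from a dimension count and generic smoothness.
\end{proof}

Let $\eta_V(\bP,d)$ be the number of curves with contact $\bP$ and degree $d$. By the lemma, it depends only on $V$ outside codimension two. The lemma also shows that $\ord_{z_i}$ on $\CC(M\times\PP^1)$ restricts on $\CC(V)$ to the monomial valuation $\nu(P_i)$. If this valuation is nontrivial, $f$ meets the corresponding boundary divisor at a general point, with the corresponding multiplicity. Thus the $\eta_V$ are the naive counts of~\cite[Definition~1.1]{KY} and~\cite[Theorem~1.1]{Man}.

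\subsection{Multisections}
The contact and degree of a curve satisfy $\sum\nu(P_i)+\sum d_jv_j=0$. Given $(\bP,d)$ with this property, define $\wt(\bP,d)=t^\beta q^e$ by
\begin{equation}\label{eq:wt}
E_j\cdot\beta=d_j,\qquad D_\rho\cdot\beta=\sum_i\sum_{p\in P_i}\varphi_\rho(p),\qquad e=d_0+\sum_{j=1}^rd_j\,\alpha(u_j)+\sum_i\alpha(P_i).
\end{equation}
Here $\varphi_\rho$ is the piecewise linear function on the fan corresponding to the component $D_\rho$ of $D$. The coordinates $(n,0)$ and $(n,1)$ of the relation above say that $\sum_i\sum_{p\in P_i}p+\sum_{j=1}^rd_ju_j=0$. So there is exactly one such class $\beta$.

\begin{proposition}\label{prop:multi}
The universal subscheme gives a bijection from curves in $H$ with contact $\bP$ to $\mathcal C(\bP)$. This set is finite. Each $C\in\mathcal C(\bP)$ is smooth and simply branched, is unramified over the $z_i$, and its normal bundle pushes forward to $\cO_{\PP^1}^{2n}$. If $C$ corresponds to a curve of degree $d$, then $\wt(\bP,d)=t^{\beta(C)}q^{-b(C)/2}$.
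\end{proposition}

\begin{proof}
Let $f$ have contact $\bP$. By Lemma~\ref{lem:free}, $\ord_{z_i}$ restricts to the monomial valuation $(\nu(P_i),1)$ on $\CC(\TT\times\PP^1)$. The proof of Lemma~\ref{lem:val} shows that its extension to $\CC(T^n\times\PP^1)$ is the monomial valuation $(P_i,1)$. So the multisection has $n$ unramified branches at $z_i$. They meet the divisors $(p,1)$, for $p\in P_i$, at distinct general points. Its closure therefore lies in $\mathcal C(\bP)$. Conversely, a member of $\mathcal C(\bP)$ gives a curve in $H$, and the same argument shows that its contact is $\bP$.

The curve $f$ meets $B$ transversely at general points, so $C$ is smooth and simply branched. The map $X^\circ\to\PP^1$ is smooth with a relative symplectic form, and so is its relative Hilbert scheme. The pushforward of the normal bundle of $C$ is the normal bundle of the corresponding section. It is trivial by the argument of Lemma~\ref{lem:free}. The degree $W\cdot\beta$ is fixed by $\bP$, so the smooth curves $C$ are bounded. Being isolated, they are finite in number.

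The rational function $a_0^2$ has divisor $B+2F_0+2\sum_{j=1}^r\alpha(u_j)F_j$ on $H$. Its pullback has order $2\alpha(P_i)$ at $z_i$. Taking degrees gives $e=-b(C)/2$.
\end{proof}

\section{Logarithmic stable pairs}\label{sec:pairs}

In this section we describe the fiber of $\ev_0$ over $h$ and prove Theorem~\ref{A}.

\subsection{Tropical curves}
The cone complex of $X$ subdivides $\RR^2\times\Sigma$. Here $\RR^2$ carries the fan of $Y$, and $\Sigma$ consists of $\ell+1$ legs glued at a \emph{center}. Let $\lambda_0,\dots,\lambda_\ell$ be the coordinates on the legs.

A logarithmic stable pair lives on the expansion of a $1$-complex $G\subset\RR^2\times\Sigma$. Each vertex $v$ carries a proper curve $C_v$. Each edge carries a weight $w_e$, the length of the intersection of the support with the corresponding divisor. For a piecewise linear function $\varphi$ with divisor $D_\varphi$, the balancing condition of~\cite[Section~4.4]{MR20} states that
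\[
\nabla\varphi(v):=\sum_{e\ni v}w_e\,\partial_e\varphi=D_\varphi\cdot C_v.
\]
Write $\bx_v$ for the image of $v$ in $\RR^2$. We need three cases.
\begin{enumerate}[(B1)]
\item For every $i$, the number $\nabla\lambda_i(v)$ is the degree of $C_v$ over $\PP^1$. It vanishes unless $v$ lies over the center.
\item The weighted sum of the outgoing directions at $v$, projected to $\RR^2$, is $s_v=-\sum_j(E_j\cdot C_v)u_j$. It vanishes if $C_v$ is contracted in $Y$, and in particular if $\bx_v$ is interior to a two-dimensional cone. If $\bx_v$ is interior to a ray, then $s_v$ is parallel to that ray.
\item View $W$ as a piecewise linear function, positive away from $0\in\RR^2$. Then $\nabla W(v)\geq0$, with equality exactly when $C_v$ is contracted in $Y$.
\end{enumerate}
There are no isolated vertices, since the corresponding components would be affine.

\subsection{A conservation law}
An edge is \emph{level} if every $\lambda_i$ is constant on it. It is \emph{radial} if it lies on a ray through the origin.

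\begin{proposition}\label{prop:radial}
If a logarithmic stable pair has $\ev_0=h$, then every edge of its $1$-complex is level or radial.
\end{proposition}

\begin{proof}
\textsc{Step I. Conservation.}
Take any point of $\PT_{\beta,\chi}(X|\partial X)$, and let $\tau$ be the cone of its image in the stack of expansions. The positions of the vertices are linear functions on $\tau$. Fix $i\geq1$, put $\lambda=\lambda_i-\lambda_0$, and project $G$ to $\RR^2\times\RR$ by $(\bx,\lambda)$. By (B1), $\nabla\lambda=0$.

Let $\pi_v\colon\tau\to\RR^3$ be the position of $v$, and let $(u_e,\mu_e)$ be the weighted direction of an oriented edge $e$ at $v$. Define a skew form on the span of $\tau$ by
\[
\omega_e(a,a')=\det\big(\pi_v(a),\,\pi_v(a'),\,(u_e,\mu_e)\big).
\]
It does not depend on the endpoint $v$ of $e$. The sum over the edges leaving $v$ is $\det(\pi_v(a),\pi_v(a'),(s_v,0))$, and this vanishes by (B2). Indeed, over a two-dimensional cone $s_v=0$. Over a ray the three vectors are coplanar. Over the origin the first two are parallel.

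The unbounded edges on legs other than $0$ and $i$ have $\omega_e=0$, because all three vectors lie in $\lambda=0$. Hence the sum of the $\omega_e$ over the upward edges crossing a regular level of $\lambda$ is a form $\omega$ independent of the level.

Such an edge lies on a line $\bx=\bx_e+\lambda u_e/\mu_e$. The intercept $\bx_e$ is linear on $\tau$, and $\omega_e=\mu_e\det(\bx_e(a),\bx_e(a'))$. At every regular level we therefore have
\begin{equation}\label{eq:flux}
\omega=\sum_e\mu_e\cdot\bx_e^\star\det,\qquad\sum_e\mu_e=n.
\end{equation}
Suppose that the intercepts of the unbounded edges on leg $0$ define a linear map of rank $2n$, with kernel $K$. Then $\omega$ has rank $2n$ and kernel $K$. At most $n$ edges cross each level, so~\eqref{eq:flux} forces their intercepts to vanish on $K$.

\textsc{Step II. Specialization.}
Stratify the moduli space into irreducible pieces on which the cone is constant. Since $h$ is very general, our pair lies on a piece that dominates $H$. Let $\tau_0$ be its cone. Over a finite extension of the function field of this piece, $\ev_0$ consists of $n$ points of $T$ with algebraically independent coordinates. Choose a real valuation, trivial on $\CC$, for which these $2n$ coordinates have $\QQ$-linearly independent values.

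By properness the valuation has a center, whose cone $\tau$ has $\tau_0$ as a face. The intercepts of the unbounded edges on leg $0$ vanish on $\tau_0$, because the generic evaluation lies in $H$. The valuation determines a point of $\tau/\tau_0$, at which these intercepts are the valuations of the $n$ points. So the image of the intercept map lies in no rational hyperplane, and the map has rank $2n$. Step~I now shows that every edge which is not level has intercept zero on $\tau_0$.
\end{proof}

\subsection{The support}

\begin{proposition}\label{prop:support}
If a logarithmic stable pair has $\ev_0=h$, then its expansion consists of $X^\circ$ with chains of $\PP^1$-bundles attached along the boundary divisors. Its support is a curve $C\in\mathcal C(\bP)$ together with reduced fibers of these bundles.
\end{proposition}

\begin{proof}
If $C_v$ dominates $\PP^1$, then $v$ lies over the center and has an edge entering a leg. This edge is radial, so $v$ is the origin. Thus $W(v)\nabla\lambda_i(v)=0$ for all $v$.

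The quantity $\lambda_i\,\partial_eW-W\,\partial_e\lambda_i$ is constant along each edge, and is zero on radial edges. All unbounded edges are radial. Summing over the flags of $G$, with weights, gives
\[
\sum_v\lambda_i(v)\,\nabla W(v)=0.
\]
By (B3) and (B2), every vertex away from the center has $s_v=0$. The radial edges at such a vertex cancel each other, by (B1). So the level edges away from the center form bounded balanced graphs in copies of $\RR^2$. A bounded balanced graph has no edges.

Suppose there is a vertex over the center other than the origin, and consider those on which $W$ is maximal. Their edges lie over the center and are bounded. By (B3), $W$ is constant on these edges and $s_v=0$. These vertices again form a bounded balanced graph, so they are isolated. This is impossible.

Thus $G$ is a subdivided union of the rays $(p,1)$, for $p\in P_i$, and the expansion is as stated. The fibers of $X^\circ\to\PP^1$ are affine. So the part $C$ of the support in $X^\circ$ is flat over $\PP^1$, and the rest is supported on fibers of the bundles. Over $z_0$ these fibers have total multiplicity $n$ and end at the $n$ distinct points of $h$. They are therefore reduced, and $C\in\mathcal C(\bP)$. By Proposition~\ref{prop:multi}, $C$ meets the other divisors transversely at distinct points. The remaining fibers are then reduced as well.
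\end{proof}

\subsection{The virtual class}

\begin{proof}[Proof of Theorem~\ref{A}]
We adapt the calculation for a smooth curve in~\cite[Section~4.2]{PT}. Fix $C\in\mathcal C(\bP)$, put $b=b(C)$, and let $C^\circ$ be the interior of $C$. A pair as in Proposition~\ref{prop:support} has the form $\cO\to\cO_{C'}(\Theta)$. Here $C'$ is $C$ with fibers attached, and $\Theta$ is an effective divisor away from the nodes and the boundary. If $\Theta$ has degree $m$, then $\chi-n=m-b/2$. Let $M_m$ be the corresponding part of $\ev_0^{-1}(h)$.

A deformation of such a pair is a deformation of $C'$ together with one of $\Theta$, since the sheaf remains locally cyclic. The normal bundle $\mathcal N$ of $C'$ is trivial on the attached fibers. By Proposition~\ref{prop:multi}, $H^1(\mathcal N)=0$ and $H^0(\mathcal N)\cong T_hH$. So $\ev_0$ is smooth along $M_m$, and $M_m$ is proper and smooth over the stack of expansions. It is a normal crossings compactification of $\Sym^mC^\circ$ by a Deligne--Mumford stack.

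For a line bundle $L$ on $C$, let $\mathcal V(L)$ be the bundle on $M_m$ with fiber $H^0(\cO_\Theta(\Theta)\otimes L)$. The logarithmic tangent bundle is $\mathcal V(\cO)$. For $F=\cO_{C'}(\Theta)$, the virtual tangent space relative to the stack of expansions is
\[
\chi(F)+\chi(F,\cO)-\chi(F,F)=\chi(\mathcal N)+\mathcal V(\cO)-\mathcal V(K)^\vee,\qquad K=(K_X+\partial X)|_C.
\]
Indeed, the left side is $\chi(\mathcal N)$ when $\Theta=0$, the term $\chi(F,F)$ does not depend on $\Theta$, and the last term comes from Serre duality. The contribution of $M_m$ is therefore $(-1)^m\int c_m(\mathcal V(K))$.

For $c\in C^\circ$, the locus where $c\in\Theta$ is a divisor in $M_m$. Its class $\kappa$ is independent of $c$, and $\mathcal V(L(c))=\mathcal V(L)+\cO(\kappa)-\cO$ in $K$-theory. Hence $c(\mathcal V(L))=c(T^{\log})(1+\kappa)^{\deg L}$. When $\deg L=-k\leq0$, this is the Chern class of the logarithmic tangent bundle after $k$ of these divisors are added to the boundary. Its degree is the Euler characteristic of the $m$th symmetric power of $C^\circ$ minus $k$ points. So
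\[
\sum_m(-q)^m\int_{M_m}c_m(\mathcal V(L))=(1+q)^{-\chi_{\mathrm{top}}(C^\circ)-\deg L}.
\]
The coefficients on both sides are polynomials in $\deg L$, so the formula holds in every degree. Now $\deg K=n(\ell-1)$ and $\chi_{\mathrm{top}}(C^\circ)=-n(\ell-1)-b$. The curve $C$ contributes $t^{\beta(C)}q^{-b/2}(1+q)^b$, as claimed.
\end{proof}

\section{The affine deformation}\label{sec:deform}

\subsection{Construction}
Let $\widetilde Z\to Z$ be the functorial log resolution of $(Z,\Delta)$. Let $H^2_{\mathrm{alg}}\subset H^2(H,\CC)$ be the image of $H^2(Z,\CC)$. It is spanned by the classes of the $F_j$, and is the kernel of restriction to $\TT$.

We will use the following consequence of semicontinuity. If a divisor has $h^0=1$ and its components deform, then the deformed divisor is the only member of its linear system.

\begin{proposition}\label{prop:deform}
Over a neighborhood $S$ of $0\in H^2(Z,\CC)$ there are smooth projective families $\widetilde\cZ\to\cZ\to S$, deforming $\widetilde Z\to Z$, with the following properties.
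\begin{enumerate}[(i)]
\item The boundary of $\widetilde Z$ deforms to a relative simple normal crossings divisor. Its complement $\cH$ embeds in $\cZ$.
\item The form $\sigma$ deforms to logarithmic symplectic forms $\sigma_s$ on the fibers $H_s$, with $[\sigma_s]-[\sigma]\in H^2_{\mathrm{alg}}$. The derivative of $[\sigma_s]$ at $0$ is the restriction map, up to sign.
\item There is a proper map $\Psi\colon\cH\to\mathbb A^k\times S$. On $H$ it is the Hilbert--Chow morphism followed by a finite map. For very general $s$, the variety $H_s$ is affine.
\end{enumerate}
\end{proposition}

\begin{proof}
The sheaf $\mathfrak g$ of closed holomorphic $1$-forms on $Z$ is a sheaf of Lie algebras, with $[df,dg]=d\{f,g\}$. Since $H^i(\mathfrak g)=F^1H^{i+1}(Z,\CC)$, we have $H^1(\mathfrak g)=H^2(Z,\CC)$ and $H^2(\mathfrak g)=0$. Infinitesimal $\exp\mathfrak g$-torsors are therefore unobstructed.

The sheaf $\mathfrak g$ acts by Hamiltonian vector fields. These preserve $\Delta$, and so lift to logarithmic vector fields on $\widetilde Z$~\cite[Corollary~4.7]{GKK}. We obtain a formal deformation of $\widetilde Z$ with its boundary, whose Kodaira--Spencer map is contraction with the Poisson bivector. Artin approximation~\cite{Art68} in the Kuranishi space gives an analytic family with the same derivative.

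All line bundles deform, since $H^2(\cO)=0$. The pullback of a sufficiently ample bundle on $Z$ has no higher cohomology, and defines $\widetilde\cZ\to\cZ$. The relative canonical divisor has $h^0=1$, so it stays in the boundary. This proves (i).

The quotient $H^2(H)/H^2_{\mathrm{alg}}$ embeds in $H^2(\TT)$, so it has type $(2,2)$. By mixed Hodge theory~\cite{Del}, the logarithmic $2$-forms on $H_s$ map isomorphically to it. Let $\sigma_s$ be the form with the same image as $\sigma$. The divisor of $\Omega$, as a section of the log canonical bundle, is exceptional over $Z$ and has $h^0=1$. So $\sigma_s^n$ does not vanish on $H_s$. Modulo $F^2$, the derivative of $[\sigma_s]$ is the contraction of the Kodaira--Spencer class with $\sigma$. This proves (ii).

By~\eqref{eq:scala}, the base point free system $|W^{(n)}|$ deforms, and it gives $\Psi$. A compact curve in $H_s$ has nonzero class in $H_2(Z)$, and $\sigma_s$ has period zero on it. By (ii), the period over any class in $H_2(H,\ZZ)$ with nonzero image in $H_2(Z)$ is a nonconstant function of $s$. So $\Psi$ is finite on a very general fiber.
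\end{proof}

\subsection{The deformed torus}
The next statement is proved in Section~\ref{sec:persist}.

\begin{proposition}\label{prop:persist}
After shrinking $S$, the functions $\xi_{k,\epsilon}$ extend to meromorphic functions on $\cZ$, holomorphic near $\TT\times\{0\}$. For very general $s$ they make $(H_s,\sigma_s)$ a model. For $0\leq j\leq r$, the closures of its divisors $F_j$ form a flat family $\cF_j$ deforming the closure of $F_j\subset H$. The coefficients $c_j(s)$ are nowhere vanishing holomorphic functions on $S$.
\end{proposition}

The torus $\TT$ acts on the space of coefficients through the characters $m_j$, and $V(c)$ depends only on the orbit of $c$.

\begin{lemma}\label{lem:generic}
The map $c\colon S\to(\CC^\star)^J/\TT$ is a submersion at $0$.
\end{lemma}

\begin{proof}
The expression for $\sigma$ in the $\dlog\xi_{k,\epsilon}$ defines a closed meromorphic form on $\cH$. Its residue along the $j$th divisor is $\dlog c_j$. Stokes' theorem gives $d[\sigma_s]=\pm2\pi i\sum_j[F_j]\dlog c_j$. By Proposition~\ref{prop:deform}, this derivative surjects onto the span of the $[F_j]$. The relations among these classes are $\sum_j\langle m,v_j\rangle[F_j]=0$. Since $\sigma$ is nondegenerate, they form exactly the tangent space to the $\TT$-orbit.
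\end{proof}

\subsection{Limits of curves}
Replace $S$ by a very general line through $0$, with coordinate $s$. Let $\mathbb K$ be the field of convergent Puiseux series in $s$. We keep the $z_i$ and the coordinates of $h$ constant and very general. The numbers $\eta_{H_s}$, for very general $s$, can then be computed over $\mathbb K$.

\begin{lemma}\label{lem:limit}
Let $f_s$ be a curve with contact $\bP$ over $\mathbb K$. None of the points where it meets the divisors $F_j$ tends to any of $z_0,\dots,z_\ell$ as $s\to0$.
\end{lemma}

\begin{proof}
Call these points $w$, and write $j(w)$ for the index of the divisor. The zeros and poles of $\xi\circ f_s$ have orders $\nu(P_i)$ at $z_i$ and $v_{j(w)}$ at $w$. Moreover $\xi^{m_{j(w)}}(f_s(w))=c_{j(w)}$.

Let $k_0\subset\CC$ be a countable field containing the $z_i$ and the Taylor coefficients of the $c_j$. The coordinates of $h$ are algebraically independent over $k_0$. Choose a real valuation on $\CC$, trivial on $k_0$, for which they have $\QQ$-linearly independent values. Compose it with the $s$-adic valuation to get a valuation on $\mathbb K$ with values in $\RR^2$, ordered lexicographically. Call the elements of $0\times\RR$ \emph{infinitesimal}. Each $c_j$ has value zero. The valuation $\bx$ of $h$ is infinitesimal and lies on no rational hyperplane.

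Consider the tree spanned by the $z_i$, the points $w$, and the Gauss point $o$. The valuation of $\xi\circ f_s$ maps it to $N\otimes\RR^2$, as a balanced tropical curve. A \emph{twig} is a branch all of whose ends are points $w$. The pairing $\sigma(\text{slope},\text{position})$ is constant along edges and additive at vertices. It is zero on the end at $w$, because $c_{j(w)}$ has value zero. So it vanishes on every edge of a twig. By looking at a first edge of nonzero slope, we see that each twig is attached at a position lying on a rational hyperplane.

The end at $z_0$ is contracted to $\bx$. So no twig is attached on the path from $z_0$ to $o$, including $o$, and $o$ has position $\bx$.

Now follow the path from $o$ to $z_i$, with $\varrho$ the distance from $o$. We claim that on each segment the position is $\bx'+\varrho p$, where $p\in N$ and $\bx'\in\mathrm{GL}(N_\QQ)\,\bx$. Assume this for one segment, and suppose the segment ends at a point where twigs are attached. There we have
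\[
\sigma(v,\bx')+\varrho\,\sigma(v,p)=0
\]
for some nonzero $v\in N$. The first term is nonzero, so $\sigma(v,p)\neq0$ and $\varrho$ is infinitesimal. The position is the projection of $\bx'$ along $p$ to the hyperplane $\sigma(v,\cdot)=0$. It lies on no other rational hyperplane. The slope therefore changes by a multiple of $v$, and $\bx'$ changes by a rational transvection. This proves the claim.

Thus every twig is attached at infinitesimal distance from $o$. If $w$ tended to $z_i$, its twig would be attached at a distance that is not infinitesimal.
\end{proof}

\subsection{Lifting curves}

\begin{theorem}\label{thm:compare}
For very general $s$,
\[
\sum_d\eta_{H_s}(\bP,d)\,\wt(\bP,d)=\langle P_1,\dots,P_\ell\rangle.
\]
\end{theorem}

\begin{proof}
\textsc{Step I. The limit.}
Let $f_s$ be a curve over $\mathbb K$. By Lemma~\ref{lem:limit}, away from finitely many points $\xi\circ f_s$ converges to a rational map $f_0\colon\PP^1\dashrightarrow\TT$ with $f_0(z_0)=h$. On a fixed disc around $z_i$, the function $(z-z_i)^{-\nu(P_i)}\xi\circ f_s$ converges uniformly in $\TT$.

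Remove the discs around $z_1,\dots,z_\ell$. On what remains, $\Psi\circ f_s$ converges uniformly by the maximum principle. So $f_0$ is a curve in $H$ with contact $\bP$, and corresponds to some $C\in\mathcal C(\bP)$. Since $\Psi$ is proper, $f_s$ maps a small disc around any point $w$ close to the connected component of the fiber of $\Psi$ through $f_0(w)$. This component is a point, unless $w$ is one of the $b=b(C)$ branch points. In that case it is a curve $\delta$.

\textsc{Step II. A branch point.}
Near $\delta$, the variety $H$ is the product of a polydisc with the minimal resolution of an $A_1$ singularity. The contraction of $\delta$ and the coordinates of the polydisc extend to $\cH$, since the singularity is rational. We obtain a simultaneous resolution of a deformation of the $A_1$ singularity. By~\cite{Art74}, it is the blowup $\mathcal R^+$ of the ideal $(X_1,X_3-\mu)$ in
\[
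X_1X_2=(X_3-\mu)(X_3+\mu).
\]
Here $\mu$ is a function of $s$ and the polydisc coordinates that vanishes for $s=0$. After shrinking, it vanishes only there, since the very general $H_s$ has no compact curves. Let $\mathcal R^-$ be the blowup of $(X_1,X_3+\mu)$. The two families have the same central fiber, and agree where $s\neq0$ or $X_1\neq0$.

Since $f_0$ is transverse to $B$, we may assume that $X_1\circ f_0$ has a simple zero. Then $X_1\circ f_s$ has one simple zero nearby, and at that point exactly one of $X_3-\mu$ and $X_3+\mu$ vanishes.

In the first case $(X_3-\mu)/X_1$ is holomorphic along $f_s$. So $f_s$ converges uniformly to $f_0$ in $\mathcal R^+$. In the second case $f_s$ converges uniformly to $f_0$ in $\mathcal R^-$. Then $(X_3-\mu)/X_1$ has one simple pole, so the limit cycle in $\cH$ acquires one copy of $\delta$.

\textsc{Step III. Counting.}
Let $I$ be a subset of the branch points. We glue a smooth fibration over $\PP^1\times S$, defined near the graph of $f_0$. Over discs around the points of $I$ we use $\mathcal R^-$. Over a disc around $z_i$ we use $\TT$, attached by multiplication by $(z-z_i)^{\nu(P_i)}$. Elsewhere we use $\cH$.

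The curves with limit $f_0$, for which the second case occurs exactly at $I$, are the deformations of the section $f_0$ that pass through $h$. The normal bundle of this section in the central fiber is trivial, by Lemma~\ref{lem:free}. Its twist by $\cO(-z_0)$ has no cohomology, so there is exactly one such deformation.

The limit cycle is $f_0+|I|\delta$. We have $\delta\cdot F_0=1$, and $\delta\cdot F_j=0$ for $1\leq j\leq r$. By~\eqref{eq:wt} and Proposition~\ref{prop:multi}, the deformed curve has weight $t^{\beta(C)}q^{|I|-b/2}$. Summing over $I$ gives $t^{\beta(C)}q^{-b/2}(1+q)^b$, and we conclude by Theorem~\ref{A}.
\end{proof}

\section{The mirror algebra}\label{sec:algebra}

Fix a very general $s$. Then $H_s$ is a smooth affine variety containing $\TT$, and the invariant volume form extends to it without zeros. It is therefore log Calabi--Yau, and the integer points of its essential skeleton are identified with $N$.

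\subsection{The Frobenius structure}
We use the following result.

\begin{theorem}[{\cite[Theorems~1.2 and~1.6]{KY}}]\label{thm:KY}
Let $V$ be a smooth affine log Calabi--Yau variety containing an open torus, with a projective simple normal crossings compactification $\overline V$. Consider the free $\ZZ[\mathrm{NE}(\overline V)]$-module on the integer points of the essential skeleton. For $\ell\geq2$, the naive curve counts define nondegenerate $\ell$-linear forms on it. There is a unique finitely generated commutative algebra structure with unit $\theta_0$ for which these forms give the coefficient of $\theta_0$ in a product. Its structure constants have nonnegative coefficients. In characteristic zero, its fibers are Gorenstein, semi-log-canonical and $K$-trivial of dimension $\dim V$.
\end{theorem}

For $V=U$ this algebra is the Gross--Hacking--Keel algebra, by~\cite{Man}.

\begin{proof}[Proof of Theorem~\ref{B}]
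Apply Theorem~\ref{thm:KY} to $H_s\subset\widetilde Z_s$, and invert the monomials. We have $H_2(\widetilde Z_s,\ZZ)=\Lambda\oplus\ZZ^k$, where the second summand records degrees on the exceptional divisors.

Choose a basis of the Picard group adapted to this splitting. Each member is a combination of boundary divisors and pullbacks of $\cF_0,\dots,\cF_r$. Its degree on a curve is a linear function of $d_0,\dots,d_r$, plus one term for each $z_i$ that depends only on $P_i$. The linear functions are those in~\eqref{eq:wt}, and are zero for the exceptional divisors. For $\det\cO^{[n]}$ this is seen from its rational section $a_0$. So the class of a curve is the exponent of $\wt(\bP,d)$ plus $\sum_i\kappa(P_i)$, for some function $\kappa$ with $\kappa(0)=0$.

Rescale the basis element at $\nu(P)$ by the monomial with exponent $-\kappa(P)$, and call it $\theta_P$. By Theorem~\ref{thm:compare}, the multilinear forms become $\langle P_1,\dots,P_\ell\rangle$. They take values in $\ZZ[\Lambda]$ and are nondegenerate over it. Base change along $\ZZ[\Lambda\oplus\ZZ^k]\to\ZZ[\Lambda]$ gives the product on $A_n$. It is unique, because the nondegenerate two-point form and the three-point form determine it. Uniqueness and Theorem~\ref{A} give invariance under $q\mapsto q^{-1}$. This proves (i) and (ii).

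At $q=-1$, only curves with $b(C)=0$ contribute to Theorem~\ref{A}. These are disjoint unions of $n$ sections, one through each point of $h$. Conversely, $n$ sections through very general points are disjoint, by the proof of Lemma~\ref{lem:free} applied to $U$. So the linear isomorphism in (iii) identifies the multilinear forms with those of the trace on $A_1^{\otimes n}$. The two-point form on $A_1^{\otimes n}$ is nondegenerate. By averaging, so is its restriction to the invariants. The isomorphism is therefore multiplicative.
\end{proof}

\subsection{Theta functions}\label{sec:theta}
Write $\mathsf z^v$ for the monomials of $\ZZ[N]$. Up to equivalence, there is a unique consistent scattering diagram in $N_\RR$ whose incoming walls are the hyperplanes $\sigma(v_j,\cdot)=0$ with functions $1+\zeta_j\mathsf z^{v_j}$. The theta function $\vartheta_v$ is the sum over broken lines with initial monomial $\mathsf z^v$ that end at a fixed general point~\cite{GHKK}.

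The following is Mandel's theorem in our notation. His seed is obtained from ours by adding, as frozen vectors, the rays of a sufficiently fine complete fan. Curve classes are recorded by their intersections with the boundary and the exceptional divisors, as in~\cite[Section~2]{Man}.

\begin{theorem}[{\cite[Theorem~1.1]{Man}}]\label{thm:Mandel}
Suppose that $c$ is general and that $V(c)$ contains no complete curves. Then $\eta_{V(c)}(\bP,d)$ is the coefficient of $\zeta^d\mathsf z^0$ in $\vartheta_{\nu(P_1)}\cdots\vartheta_{\nu(P_\ell)}$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{C}]
By Lemma~\ref{lem:generic}, the coefficients $c=c(s)$ are very general modulo $\TT$. The torus and the exceptional divisors of $V(c)$ are affine. So a complete curve would meet the torus, with intersection numbers $d\neq0$ satisfying $\sum d_jv_j=0$. Weil reciprocity would give $\prod c_j^{d_j}=\pm1$, which is excluded. Thus Theorem~\ref{thm:Mandel} applies. By Lemmas~\ref{lem:model} and~\ref{lem:free} we have $\eta_{H_s}=\eta_{V(c)}$, and Theorem~\ref{thm:compare} finishes the proof.
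\end{proof}

\section{A first example}\label{sec:example}

Take $U=T$ and $n=2$. Let $P_i=\{p_i,0\}$, where $p_1,\dots,p_4$ are $(1,0)$, $(-1,0)$, $(0,1)$ and $(0,-1)$. The class $\beta$ is determined by these data, and we omit it.

On a curve $C\in\mathcal C(\bP)$, each of $x$ and $y$ has one zero and one pole. If $C$ is disconnected, each function is nonconstant on exactly one of the two sections. This gives four curves.

If $C$ is connected, then it is rational and $b(C)=2$. Take $z_0=\infty$. Choose a coordinate $w$ on $C$ such that the points over $z_0$ are $0$ and $\infty$, and the pole of $x$ is at $1$. Then $z=a_1w+a_2/w+a_3$. The point $h$ fixes the ratio $\lambda$ of the zero and the pole of $x$, and the corresponding ratio $\mu$ for $y$. If $w_0$ is the pole of $y$, the conditions are
\[
z(\lambda)=z_1,\qquad z(1)=z_2,\qquad z(\mu w_0)=z_3,\qquad z(w_0)=z_4.
\]
They express $a_1$, $a_2$, $a_1w_0$ and $a_2/w_0$ as affine functions of $a_3$. Equating the two expressions for $a_1a_2$ gives a quadratic equation with leading coefficient $\lambda/(1+\lambda)^2-\mu/(1+\mu)^2$. So there are two connected curves, and
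\[
\langle P_1,P_2,P_3,P_4\rangle=4+2(q+2+q^{-1}).
\]
At $q=-1$ this is the constant term of $(x_1+x_2)(x_1^{-1}+x_2^{-1})(y_1+y_2)(y_1^{-1}+y_2^{-1})$, in agreement with Theorem~\ref{B}(iii).

\section{Persistence of the torus}\label{sec:persist}

It remains to prove Proposition~\ref{prop:persist}. We contract $Z$ birationally to a Grassmannian, which is rigid. The symplectic form is then used to show that the image of the boundary is rigid too. Here $S$ is the full base of Proposition~\ref{prop:deform}, and we shrink it as needed.

\subsection{Contraction to a Grassmannian}
Let $V_n$ be the space of polynomials in $x$ of degree at most $n$. Then $V_n\oplus\CC y=H^0(Y,L)$ for a globally generated line bundle $L$ without higher cohomology. Put $\mathcal L=\det L^{[n]}$ and $\Gr=\Gr(2,V_n\oplus\CC y)$. The system $|\mathcal L|$ defines a rational map $\phi\colon Z\dashrightarrow\Gr$, which sends a subscheme to the pencil $\langle R,\,y-Q\rangle$ of curves containing it.

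The complement of $\Gr(2,V_n)$ in $\Gr$ is the vector bundle over $\PP(V_n)$ with fiber $V_n/\CC R$. The map $\phi$ identifies $T^{[n]}\smallsetminus F_0$ with the complement $\Gr^\circ$ of three prime divisors
\[
\Gamma_0=\{R(0)=0\},\qquad \Gamma_\infty=\{R(\infty)=0\},\qquad \Gamma_{\mathrm{res}}=\{\mathrm{Res}(R,Q)=0\},
\]
of degrees $1$, $1$ and $n$. These are the birational images of $D_\rho^{(n)}$ for $\rho=(1,0)$, $(-1,-n)$ and $(0,1)$. So $\phi^{-1}$ is an open immersion outside codimension two.

The divisors contracted by $\phi$ are the other components of $\Delta$ and the closures of $F_0,\dots,F_r$. All of them deform to $\cZ$. For the boundary components this holds by construction. For the others it follows from~\eqref{eq:scala}, which gives $h^0=1$ and $h^1=0$. Here the closure of $F_0$ is the divisor of $a_0$ as a section of $\det\cO((n-1)\Phi)^{[n]}$, where $\Phi$ is a fiber of $x\colon Y\to\PP^1$. This defines the families $\cF_0,\dots,\cF_r$.

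\begin{lemma}\label{lem:contract}
The map $\phi$ extends to a bimeromorphic map $\cZ\dashrightarrow\Gr\times S$. The images of the three boundary components are flat deformations of $\Gamma_0$, $\Gamma_\infty$ and $\Gamma_{\mathrm{res}}$. For very general $s$, the map $\phi_s$ is an isomorphism from $H_s\smallsetminus(\cF_0\cup\dots\cup\cF_r)$ to their complement.
\end{lemma}

\begin{proof}
A section of $\mathcal L^k$ restricts to a section of $\cO_\Gr(k)$. So the section ring of $\mathcal L$ is the Pl\"ucker ring, which is generated in degree one. Since $H^1(\mathcal L)=0$, all sections of all powers extend to the germ of $S$. The relative section ring thus defines a flat deformation of $\Gr$, which is trivial. This extends $\phi$.

The extension is a local isomorphism at the general point of $Z$. For very general $s$ we have $h^0(\mathcal L_s^k)=h^0(\cO_\Gr(k))$ for all $k$. Comparing growth rates shows that $\phi_s$ has degree one. The locus where $\phi^{-1}$ is not a local isomorphism has codimension at least two in the central fiber, and hence in every fiber.

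The Jacobian of $\phi_s$ is a section of $K\otimes\mathcal L^{n+2}$. For $s=0$ its divisor is $\phi$-exceptional, so it has $h^0=1$. Therefore $\phi_s$ contracts exactly the deformations of the divisors listed above. The anticanonical section $\sigma_s^{-n}$ descends to $\Gr$, and its divisor deforms $\Gamma_0+\Gamma_\infty+\Gamma_{\mathrm{res}}$. Its components are the images of the three boundary divisors. The two open sets in the last assertion are now isomorphic in codimension one. For very general $s$ both are smooth and affine, so they are isomorphic.
\end{proof}

\subsection{Rigidity of the boundary}

\begin{lemma}\label{lem:rigid}
After an automorphism of $\Gr\times S$ that is trivial for $s=0$, the three deformed divisors are constant.
\end{lemma}

\begin{proof}
\textsc{Step I. The ruling.}
The base point free system $|\Phi^{(n)}|$ deforms by~\eqref{eq:scala}, and gives a morphism $\varpi_s\colon Z_s\to\PP^n$. For $s=0$ it is the map $R$ to $\PP(V_n)$. Its general fiber is $(\PP^1)^n$, and $\Delta$ cuts out the toric boundary. The $2n$ components of this boundary persist in nearby fibers, by Proposition~\ref{prop:deform}(i). So the general fiber of $\varpi_s$ has the same form.

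The periods of $\sigma_s$ on tubes around boundary divisors are independent of $s$, since $H^2_{\mathrm{alg}}$ vanishes on tubes. In particular the fibers are Lagrangian.

Let $\widetilde\Delta_s\subset\widetilde Z_s$ be the strict transform of the deformation of $D_{(0,1)}^{(n)}$. The residue of $\sigma_s$ along it is a logarithmic $1$-form with constant periods. Up to sign it is $\dlog x$, for a rational function $x$ on $\widetilde\Delta_s$ that deforms the coordinate of the point on $D_{(0,1)}$. The zeros and poles of $x$ are boundary strata with constant multiplicities. They are disjoint, so $x$ is a morphism to $\PP^1$. It is constant on each of the $n$ components of a general fiber of $\varpi_s$.

The image of $(x,\varpi_s)$ is thus a divisor of bidegree $(n,1)$ in $\PP^1\times\PP^n$, deforming
\[
\mathcal I=\{(x,R):R(x)=0\}\cong\PP^1\times\PP^{n-1}.
\]
We use it to identify $\PP^n$ with $\PP(V_n)$, so that the image is $\mathcal I$ for all $s$.

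The divisor $(x^\star0)^{(n)}$ on $Z$ deforms to the pullback of a hyperplane under $\varpi_s$. The zero divisor of $x$ on $\widetilde\Delta_s$ lies over this hyperplane, which is therefore $\{R(0)=0\}$. So $\Gamma_{0,s}$ lies over $\{R(0)=0\}$. In the same way, $\Gamma_{\infty,s}$ lies over $\{R(\infty)=0\}$.

\textsc{Step II. A circle action.}
Let $x_1,\dots,x_n$ be the roots of $R$. The Hamiltonian vector field of $\log x_i$ is a translation-invariant field on each general torus fiber. Since $\pm\dlog x_i$ is the residue of $\sigma_s$ along the $i$th boundary component, this field generates the rotation of the $i$th factor of $(\PP^1)^n$. So the Hamiltonian field of $\log(R(0)/R(\infty))$ has a periodic flow, with period independent of $s$.

This field is regular on $\Gr$. Indeed, at the generic points of the three divisors, $\sigma_s$ is nondegenerate as a logarithmic form and $\dlog(R(0)/R(\infty))$ is logarithmic. We obtain a family of $\Gm$-actions on $\Gr$. After conjugation it is the constant action that scales $y$.

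The subsystem $\bigwedge^nV_n\subset H^0(\mathcal L)$ is $|\Phi^{(n)}|$ plus a fixed divisor. That divisor is the closure of $F_0$ plus a combination of $F_1,\dots,F_r$ and boundary components. So the subsystem deforms to a space $\Pi_s$ of linear forms on $\Gr$ that defines $\varpi_s$. Each of its members is $\Gm$-invariant as a divisor, so $\Pi_s$ lies in one weight space. By continuity $\Pi_s=\bigwedge^nV_n$. After a further linear change of $V_n$, the map $\varpi_s$ is the standard projection $\langle R,y-Q\rangle\mapsto R$. Now $\Gamma_{0,s}$ and $\Gamma_{\infty,s}$ are constant.

\textsc{Step III. The resultant.}
The divisor $\Gamma_{\mathrm{res},s}$ is $\Gm$-invariant, so its equation is homogeneous of degree $n$ in $Q$. For general $R$ it has $n$ components, one for each root. It is therefore a product of linear forms in $Q\in V_n/\CC R$.

This defines a meromorphic map $\mathcal I\times S\dashrightarrow\PP(V_n^\vee)$. The equation does not vanish identically on any fiber, since this holds for $s=0$. So the graph is finite over the smooth space $\mathcal I\times S$, and the map is holomorphic. For $s=0$ it contracts the factors $\PP^{n-1}$ of $\mathcal I$, and hence it does so for all $s$. The linear form attached to $(x,R)$ thus depends only on $x$. It kills every $R$ with $R(x)=0$, so it is evaluation at $x$. Hence $\Gamma_{\mathrm{res},s}$ is the resultant divisor.
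\end{proof}

\subsection{Orders of vanishing}

\begin{proof}[Proof of Proposition~\ref{prop:persist}]
Pull back the functions $\xi_{k,\epsilon}$ from $\Gr$. For very general $s$, Lemmas~\ref{lem:contract} and~\ref{lem:rigid} give open immersions $\TT\subset\Gr^\circ\subset H_s$. The complement of $\TT$ consists of the Hankel divisors in $\Gr^\circ$ and the fibers of $\cF_0,\dots,\cF_r$, which are prime. The form $\sigma_s$ is invariant on $\TT$. It equals $\sigma$ there, because $H^2_{\mathrm{alg}}$ vanishes on compact tori in $\TT$. It remains to compute the orders of $\xi$ along the $\cF_j$.

Let $1\leq j\leq r$, and work in $\cH$ near a general point of $F_j\subset H$. The roots $x_i$ of $R$ are distinct points of $\PP^1$. So $x_i$ and $y_i=Q(x_i)$ are meromorphic functions, with zeros and poles only along $\cF_j$. Their orders can be read off at $s=0$. Each determinant $a$ therefore has order at least $\trop a(u_j)$ along $\cF_j$. Its restriction to $s=0$ has exactly this order. So $a$ is a unit times that power of a local equation, and $\xi$ has order $v_j$.

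Now work near a general point of $F_0$, where two roots coincide. The algebra $\cO[x]/R$ splits into a factor of rank two and $n-2$ factors of rank one. The norm of $Q$ in each factor has zeros and poles only along $\cF_0$. It is a unit for $s=0$, so it is a unit. Also $Q$ has at most a simple pole, since $\cF_0$ has multiplicity one in the fixed divisor of $\Pi_s$.

By~\eqref{eq:hankel}, the function $\pm\xi_{k,\epsilon}$ is a minor of the bilinear form
\[
(g,g')\longmapsto\sum\operatorname{Res}\ \frac{x^\epsilon gg'Q}{R}\,dx
\]
on $\cO[x]/R$. This form is block diagonal. The blocks of rank one are units. The block of rank two has unit determinant, and its entries have at most simple poles. So every minor has at most a simple pole. Comparing with $s=0$ shows that $\xi$ is a unit times the $v_0$th power of a local equation.

Thus $H_s$ is a model for very general $s$. The coefficients of the Hankel divisors are constant. For $0\leq j\leq r$, the function $\xi^{m_j}$ is a unit on $\cH$ near a general point of $F_j$. Its restriction $c_j(s)$ to $\cF_j$ is therefore holomorphic and nowhere zero.
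\end{proof}

\end{document}
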